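\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\calA}{\mathcal A}\nc{\calB}{\mathcal B}\nc{\calC}{\mathcal C}
\nc{\calE}{\mathcal E}\nc{\calF}{\mathcal F}\nc{\calG}{\mathcal G}
\nc{\calH}{\mathcal H}\nc{\calJ}{\mathcal J}\nc{\calK}{\mathcal K}
\nc{\calL}{\mathcal L}\nc{\calM}{\mathcal M}\nc{\calN}{\mathcal N}
\nc{\calO}{\mathcal O}\nc{\calP}{\mathcal P}\nc{\calR}{\mathcal R}
\nc{\calS}{\mathcal S}\nc{\calT}{\mathcal T}\nc{\calV}{\mathcal V}
\nc{\calY}{\mathcal Y}\nc{\calZ}{\mathcal Z}
\nc{\sfB}{\mathsf B}\nc{\sfG}{\mathsf G}\nc{\sfJ}{\mathsf J}\nc{\sfQ}{\mathsf Q}
\nc{\sfT}{\mathsf T}\nc{\sfU}{\mathsf U}\nc{\sfV}{\mathsf V}
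\nc{\bbD}{\mathbb D}\nc{\bbG}{\mathbb G}\nc{\bbQ}{\mathbb Q}\nc{\bbZ}{\mathbb Z}
\nc{\La}{\Lambda}\nc{\la}{\lambda}\nc{\Ga}{\Gamma}\nc{\sig}{\sigma}
\nc{\algQl}{\bar{\bbQ}_\ell}\nc{\co}{\colon}\nc{\tU}{\tilde U}
\nc{\Gr}{\mathrm{Gr}}\nc{\GL}{\mathrm{GL}}\nc{\IC}{\mathrm{IC}}
\nc{\Fr}{\mathrm{Fr}}\nc{\Fix}{\mathrm{Fix}}\nc{\HL}{\mathrm{HL}}
\nc{\pr}{\mathrm{pr}}\nc{\cre}{\mathrm{cr}}\nc{\ann}{\mathrm{an}}
\nc{\Mod}{\mathrm{Mod}}\nc{\tr}{\on{tr}}\nc{\Spd}{\on{Spd}}\nc{\Spa}{\on{Spa}}

\begin{document}

\title[Test functions for local models of depth zero]{The test function conjecture for local models\\ of depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the test function conjecture of Haines and Kottwitz, as an identity of functions, for local models whose level is the pro-unipotent radical of a parahoric subgroup. There is no restriction on the reductive group, the parahoric, the cocharacter or the prime $p$. The central function is described by Fargues--Scholze parameters. The method also applies to Roche's principal series types of any depth. In contrast, for split groups and non-central cocharacters we show that the identity fails at every principal congruence level $n\geq 2$.
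\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Extending \cite{Ga01, HN02, PZ13}, Haines and Richarz \cite{HR21, HR20} identify the trace of Frobenius on the nearby cycles of parahoric local models with an explicit central function. Ansch\"utz, Gleason, Louren\c{c}o and Richarz \cite{AGLR} remove the remaining restrictions on the group by using v-sheaf local models. This settles the parahoric case, but the conjecture \cite[Conj.~6.1.1]{Hai14} concerns all levels. At pro-$p$ Iwahori level there are pointwise formulas in the Drinfeld case \cite{HRa12} and for $\mathrm{GSp}_4$ \cite{Ma25}. The latter paper also reports on ongoing work of Haines--Li--Stroh and of Li for linear and symplectic groups, and integral models at this level are studied in \cite{PR26}. At deeper level there are results on twisted orbital integrals for general linear groups, cf.~\cite{Sc11, SS13}.

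Here we prove the pointwise identity at all levels of depth zero, for instance $\Ga(p)$, and for all groups. The representations involved now include all supercuspidals of depth zero, so the reduction to minimal Levi subgroups used in \cite{HR20} is not available. Instead we compare nearby cycles directly with the excursion operators of \cite{FS}.

\subsection{Formulation of the main result}
Let $F/\bbQ_p$ be finite, with ring of integers $\calO$, uniformizer $\varpi$ and residue field $k=\mathbb F_q$. We write $F_r/F$ for the unramified extension of degree $r$, $k_r$ for its residue field, and $\sig$ for the $q$-Frobenius. Consider a triple $(G,\{\mu\},\calG)$ consisting of a connected reductive $F$-group, an arbitrary conjugacy class of geometric cocharacters defined over a finite extension $E/F$, and a parahoric $\calO$-model. Let $\sfG$ be the maximal reductive quotient of $\calG_k$, and put
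\[
K_r=\calG(\calO_{F_r}),\qquad K_r^+=\ker\big(K_r\to\sfG(k_r)\big).
\]
We omit the index if $r=1$.

Let $M_{\{\mu\}}$ be the v-sheaf local model over $\Spd\calO_E$ of \cite{SW20, AGLR}. Restricting its universal $\calG$-torsor to the divisor $\varpi=0$ and pushing out gives a $\sfG$-torsor $M^+_{\{\mu\}}\to M_{\{\mu\}}$, cf.~\S\ref{sec:Gr}. Its generic fiber is $\Gr_G^{\leq\{\mu\}}\times\sfG$, and $M^+_{\{\mu\}}(k_r)\subset G(F_r)/K_r^+$.

Fix $\ell\neq p$ and $q^{1/2}\in\algQl$. The Lang covering $h\mapsto h\sig(h)^{-1}$ attaches to each finite dimensional $\algQl$-representation $\rho$ of $\sfG(k)$ a local system $\calL_\rho$ on $\sfG$. A $K^+$-level structure on a shtuka with Frobenius $b\sig$ is a solution in $\sfG$ of $h\sig(h)^{-1}=b\bmod\varpi$. Thus $\calL_\rho$ models the $\rho$-part of the covering of level $K^+$, as in \cite{GL17}. Its trace function on $\sfG(k_r)$ is the Shintani lift
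\[
\Theta_{\rho,r}(g)=\tr\rho\big(h^{-1}\,g\,\sig(g)\cdots\sig^{r-1}(g)\,h\big),\qquad h\sig(h)^{-1}=g,
\]
which we regard as a function on $G(F_r)$ supported on $K_r$.

Let $d_\mu=\dim\Gr_G^{\leq\{\mu\}}$. Let $\IC_{\{\mu\}}$ be the intersection complex of weight zero, and $V_{\{\mu\}}$ the corresponding representation of ${}^LG_E$. Let $\Phi\in W_E$ induce the $r$-th power of the geometric Frobenius of $k$, where $r\geq1$. With $\Psi$ denoting nearby cycles on $M^+_{\{\mu\}}$, we put
\[
\tau^\Phi_{\{\mu\},\rho}(\delta)=(-1)^{d_\mu}\tr\big(\Phi\,|\,\Psi(\IC_{\{\mu\}}\boxtimes\calL_\rho)_\delta\big),\qquad \delta\in M^+_{\{\mu\}}(k_r),
\]
and extend this function by zero to $G(F_r)/K_r^+$. Let $z^\Phi_{\{\mu\}}$ be the element of the Bernstein center of $G(F_r)$ which acts on every smooth irreducible representation $\pi$ by $\tr(\varphi_\pi(\Phi)\,|\,V_{\{\mu\}})$. Here $\varphi_\pi$ is the semisimple parameter of \cite{FS}.
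\medskip

\noindent\textbf{Main Theorem.} {\it For all $(G,\{\mu\},\calG)$, $\rho$ and $\Phi$, the complex $\Psi(\IC_{\{\mu\}}\boxtimes\calL_\rho)$ is constructible, and
\[
\tau^\Phi_{\{\mu\},\rho}\;=\;z^\Phi_{\{\mu\}}*\Theta_{\rho,r}
\]
as functions on $G(F_r)$. In particular, let $\rho$ be the regular representation, let $r=1$, and give $K$ volume $1$. Then $\tau^\Phi_{\{\mu\},\rho}$ is the unique central element of the Hecke algebra $\calH(G(F),K^+)$ which acts on each $\pi^{K^+}$ by $\tr(\varphi_\pi(\Phi)\,|\,V_{\{\mu\}})$.}
\medskip

For trivial $\rho$ we have $\Theta_{\rho,r}=1_{K_r}$, and $\varphi_\pi(\Phi)$ is the Satake parameter of a $K_r$-spherical $\pi$ by \cite{Li22}. We then recover the identity of \cite{AGLR}, which is the v-sheaf form of the identity in the Main Theorem of \cite{HR20}. Semisimple traces and independence of $\ell$ are discussed in \S\ref{sec:values}.

\subsection{Other results}
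One would like to have the same statement at every level. For $n\geq1$ put $K(n)=\ker(K\to\calG(\calO/\varpi^n))$, and let $\sfG_n$ be the perfect $k$-group of $n$-jets of $\calG$, so that $\sfG_n(k)=K/K(n)$. The above construction also gives a $\sfG_n$-torsor over $M_{\{\mu\}}$. Theorem \ref{thm:trace} is a criterion, valid for all $n$, for a sheaf on $\sfG_n$ to satisfy the expected identity.

\subsubsection{Principal series of any depth}
Let $\calG$ be split reductive, with split maximal torus $T$. Assume Roche's conditions on $p$: one has $p>m+1$ if there is a factor $A_m$, $p>2$ for $B_m,C_m,D_m$, $p>3$ for $F_4$, $p>5$ for $G_2,E_6$, and $p>7$ for $E_7,E_8$. Let $(J_\chi,\rho_\chi)$ be the type attached in \cite{Ro98} to a smooth character $\chi$ of $T(\calO)$. For large $n$, the character $\rho_\chi$ is the trace function of a rank one local system $\theta_\chi$ on a subgroup of $\sfG_n$, cf.~\S\ref{sec:roche}.
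\medskip

\noindent\textbf{Theorem A.} {\it The complex $\Psi(\IC_{\{\mu\}}\boxtimes\theta_\chi)$ is constructible, and the trace function of $\Phi$ on it is $(-1)^{d_\mu}z^\Phi_{\{\mu\}}*\rho_{\chi\circ N_{F_r/F}}$.}

\subsubsection{Principal congruence subgroups}
The Main Theorem itself does not extend to $\sfG_n$ for $n\geq 2$.
\medskip

\noindent\textbf{Theorem B.} {\it Let $\calG$ be split reductive, $\mu$ non-central, $r=1$ and $n\geq2$. Then $z^\Phi_{\{\mu\}}*1_{K(n)}$ is non-zero at some element of $G(F)$ whose image in $G(F)/K$ lies outside $M_{\{\mu\}}(k)$. Hence the analogue of the Main Theorem is false for the regular representation of $\sfG_n(k)$.}
\medskip

For $\GL_2$ and minuscule $\mu$, this growth of the support is visible in Scholze's formula for the semisimple test function \cite{Sc11}. Theorem B does not concern the weaker form of the conjecture, which only prescribes twisted orbital integrals.

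\subsection{Overview}
After recalling some sheaf theory in \S\ref{sec:ULA}, we study affine Grassmannians with level structure in \S\ref{sec:Gr}. Our use of formal neighborhoods follows Gleason \cite{Gl21}. In \S\ref{sec:good} we show that the relevant sheaves have locally acyclic extensions, for one and for two legs. The proof combines hyperbolic localization, used as in \cite[VI.6]{FS} and \cite[\S6]{AGLR}, with the Springer sheaf argument of \cite{MV88}. Related sheaves at pro-$p$ Iwahori level appear in \cite{Sa23, DT25} and, in mixed characteristic, in \cite{Fu26}. The Main Theorem is proved in \S\ref{sec:test}. The idea of computing an excursion operator as a local term of Frobenius comes from the ``$S=T$'' theorem of V.~Lafforgue \cite{La18}, cf.~also \cite{Wu21, AGKRRV}. Theorems A and B are proved in \S\ref{sec:positive}.

\subsection{Conventions}\label{sec:conv}
Let $C$ be a completed algebraic closure of $F$, and $\breve F\subset C$ the completed maximal unramified extension. All v-sheaves are small and live over $\bar k$. A perfect scheme $Y$ is identified with the v-sheaf $(R,R^+)\mapsto Y(R)$. Put $B=\Spd\calO_C$, $\eta=\Spd C$ and $s=\Spd\bar k$. For $X\to B^d$ we write $j\co X_\eta\to X$ for the fiber over $\eta^d$, and $X_s$ for the fiber over $s^d$. Nearby cycles are defined by $\Psi(\calA)=(j_*\calA)|_{X_s}$.

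Let $\La\ni q^{1/2}$ be the ring of integers in a sufficiently large finite extension of $\bbQ_\ell$, with maximal ideal $\mathfrak m$. We write $D(X)$ for the adic derived category of \cite[\S26]{Sc17}, and $D(X)_\bbQ$ for its isogeny category. All functors are derived. Sheaves on closed subspaces are extended by zero, and an expression such as $\calA(gy)$ denotes the pullback of $\calA$ along $(g,y)\mapsto gy$.

The Satake sheaf of a representation $V$ is denoted $\calS_V$. Hecke operators are oriented as follows. The stalk of $T_V\calA$ at a bundle $\calP$ is the cohomology of $\calA(\calP')\otimes\calS_V$ over the modifications $\calP'$ of $\calP$, where $\calS_V$ is evaluated on the position of $\calP'$ relative to $\calP$. For $\bbG_m$, geometric Frobenius elements then correspond to uniformizers, as in \cite{HR20}.

\section{Local acyclicity and actions of $\bbG_m$ on v-sheaves}\label{sec:ULA}

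\subsection{Local acyclicity}
Let $f\co X\to S$ be compactifiable and representable in locally spatial diamonds, locally of finite $\on{dim.trg}$. Let $\bbD$ be relative Verdier duality. By \cite[IV.2.23]{FS}, a complex $\calA$ is universally locally acyclic (ULA) if and only if the map
\begin{equation}\label{eq:ULA}
\bbD\calA\boxtimes\calA'\longrightarrow\mathcal Hom(\pr_1^*\calA,\pr_2^!\calA')
\end{equation}
on $X\times_SX$ is an isomorphism for $\calA'=\calA$, and then it is one for all $\calA'$. Such complexes are reflexive. They are stable under duality, base change, exterior products and proper direct images, and the property is smooth local \cite[IV.2]{FS}. They come with maps
\begin{equation}\label{eq:coev}
\on{coev}\co\Delta_*\La\to\calA\boxtimes\bbD\calA,\qquad \on{ev}\co f_!(\calA\otimes\bbD\calA)\to\La,
\end{equation}
compatible with base change and exterior products.

\begin{lem}\label{lem:j}
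Let $S=B^d$.\smallskip\\
i\textup{)} If $\calA\in D(X)$ is a Verdier dual, for example if it is ULA, then $\calA\simeq j_*j^*\calA$.\smallskip\\
ii\textup{)} Let $\calA\in D(X_\eta)$ be ULA. Then $j_*\calA$ is ULA if and only if $j_*\bbD\calA\boxtimes j_*\calA\to j_*(\bbD\calA\boxtimes\calA)$ is an isomorphism.
\end{lem}
\begin{proof}
For any v-sheaf $S'$, the direct images of $\La$ along $S'\times\eta\to S'$ and $S'\times B\to S'$ are both $\La$. The first assertion is \cite[Thm.~19.5]{Sc17}. The second holds because, for affinoid perfectoid $S'$, the source is an increasing union of inverse limits of closed discs. The cone of $\La\to j_*\La$ on $S'\times B$ is supported on the section $S'\times s$ and has direct image zero, so it vanishes. By induction $j_*\La=\La$ on $B^d$. Hence $f^!\La=j_*f_\eta^!\La$, which gives i). In ii) we get $\bbD j_*\calA=j_*\bbD\calA$. Since $\pr_2^!$ commutes with $j_*$, the map in ii) is the map \eqref{eq:ULA} for $j_*\calA$.
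\end{proof}

The isomorphism \eqref{eq:ULA}, the maps \eqref{eq:coev} and Lemma \ref{lem:j} i) extend formally to the thick subcategory of $D(X)_\bbQ$ generated by ULA complexes.

\subsection{Algebraic complexes}
Let $Y$ be a separated $\bar k$-scheme, perfectly of finite type. Analytification embeds $D^b_c(Y,\La)$ fully faithfully into $D(Y)$, and commutes with $f^*$, $f_!$ and $\otimes$, cf.~\cite[\S27]{Sc17}. We call the objects in its image \emph{constructible}. This property is \'etale local. Constructible complexes are dualizable in the category of cohomological correspondences \cite{LZ22}. Hence they are ULA over $s$, and analytification respects \eqref{eq:coev}, cf.~also \cite[App.~A]{AGLR}.

Suppose $Y$ is defined over $k$, and let $\calF$ be constructible with a map $u\co\sig^*\calF\to\calF$. Pulling back $\on{coev}$ along $(\sig,\on{id})$ and applying $u$ gives $\La_{Y(k)}\to\calF\otimes\bbD\calF$. The local terms of Frobenius are the naive ones \cite[\S2]{Va07}, which means that
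\begin{equation}\label{eq:LT}
\La[Y(k)]\to H^0_c(Y,\calF\otimes\bbD\calF)\overset{\on{ev}}{\to}\La\quad\text{sends $[y]$ to $\tr(u\,|\,\calF_y)$.}
\end{equation}

\subsection{Hyperbolic localization}
Consider a finite product over $B^d$ of bounded parts of Beilinson--Drinfeld Grassmannians of general linear groups. Let $\bbG_m$ act on it through cocharacters and the Teichm\"uller map. Let $X$ be a stable locally closed subsheaf, with fixed points and attractor $X^0\overset{q^+}{\leftarrow}X^+\overset{p^+}{\to}X$. Put $\HL=q^+_!p^{+*}$.

\begin{lem}\label{lem:HL}
On $\bbG_m$-equivariant complexes, $\HL$ commutes with base change, exterior products and $j_*$.
\end{lem}
\begin{proof}
Only $j_*$ needs an argument. If $X$ is closed, then \cite[Hypothesis IV.6.1]{FS} holds by \cite[VI.3.1]{FS}. Thus $\HL\simeq q^-_*p^{-!}$, formed with the repeller \cite[IV.6.5]{FS}, and this functor commutes with $j_*$. In general we extend by zero to the ambient space. A point attracted to a stable open subsheaf lies in that subsheaf, so $\HL$ commutes with restriction to stable opens. It also commutes with direct image from stable closed subsheaves. The same is true of $j_*$.
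\end{proof}

\section{Affine Grassmannians with level structure}\label{sec:Gr}

\subsection{Definitions}
Fix $n\geq1$, and let $d\in\{1,2\}$. We write $W$ for the $\calO$-Witt vectors, so that $\sfG_n(R)=\calG(W(R)/\varpi^n)$. Let $\calG_n$ be the smooth affine model of $G$ with $\calG_n(A)=\ker(\calG(A)\to\calG(A/\varpi^n))$ for flat $\calO$-algebras $A$.

A map $S=\Spa(R,R^+)\to B^d$ consists of continuous $\bar k$-algebra maps $x_i\co\calO_{C^\flat}\to R^+$, the \emph{legs}. Put $\xi_i=\varpi-[x_i(\varpi^\flat)]$ and $\xi=\prod_i\xi_i$. Let $\calY_S=\Spa W(R^+)\setminus V([t])$ for a pseudo-uniformizer $t$. Let $X_d(S)$ be the set of isomorphism classes of triples $(\calP,\alpha,\epsilon)$ with
\[
\begin{cases}
\text{$\calP$ a $\calG$-torsor on $\calY_S$};\\
\text{$\alpha$ a trivialization away from $V(\xi)$, meromorphic along $V(\xi)$};\\
\text{$\epsilon$ a trivialization of $\calP$ modulo $\varpi^n$.}
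\end{cases}
\]
It has a base point $e_0$. Forgetting $\epsilon$ makes $X_d$ a right $\sfG_n$-torsor over the Beilinson--Drinfeld Grassmannian $\Gr_d$. The latter is ind-proper over $B^d$. For $d=1$ see \cite[\S21.2]{SW20} and \cite[\S4]{AGLR}, and $\Gr_2$ is the image of the convolution product of two copies of $\Gr_1$. All our sheaves have bounded support, and we tacitly replace $\Gr_d$ and $X_d$ by large bounded parts. Each leg gives a closed embedding $X_1\times B\subset X_2$.

Over $\eta^d$ the divisors $V(\xi)$ and $V(\varpi)$ are disjoint. Comparing $\epsilon$ with $\alpha$ gives
\begin{equation}\label{eq:generic}
X_{d,\eta}=\Gr_{d,\eta}\times\sfG_n .
\end{equation}
The special fiber $X_{d,s}$ is a $\sfG_n$-torsor over the Witt vector affine flag variety, and its set of $k$-points is $G(F)/K(n)$.

The group $\calG(\calO(\calY_S)[1/\xi])$ acts on the left by changing $\alpha$. On the second factor of \eqref{eq:generic}, an element $g$ acts through its reduction $\bar g\in\sfG_n(R)$. Let $\calJ\to\calG_{\breve\calO}$ be a map of smooth affine models. For $m\gg0$, the jet group
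\[
H_\calJ\co S\mapsto\calJ\big(\calO(\calY_S)/(\varpi\xi)^m\big)
\]
acts on a given bounded part by Beauville--Laszlo gluing. It is cohomologically smooth over $B^d$ by \cite[VI.1.12]{FS}. Hence $j_*$ preserves equivariance under $H_\calJ$.

We also use the integral loop groups
\[
L_d(S)=\calG\big(W(R^+)[1/\xi]\big)\ \supset\ L^+(S)=\calG\big(W(R^+)\big)\ \supset\ L^+_n(S)=\calG_n\big(W(R^+)\big).
\]
By Ansch\"utz's theorem \cite{An22}, every $\calG$-torsor on $\Spa W(R^+)\setminus V(\varpi,[t])$ is trivial if $S$ is a geometric point or a product of such points, cf.~also \cite{Gl21}. Extending $\calP$ by means of $\alpha$, we see that $L_1\to\Gr_1$ is a v-cover. By convolution the same holds for $d=2$. Thus
\begin{equation}\label{eq:pres}
\Gr_d=L_d/L^+,\qquad X_d=L_d\times^{L^+}\sfG_n .
\end{equation}

\subsection{The formal neighborhood of the base point}
If $t$ divides all $x_i(\varpi^\flat)$, then $L_d(S)$ maps to $G((W(R^+)/[t])[1/\varpi])$, and so does $G(F)$. We write $g\equiv g'$ if the images agree for some such pseudo-uniformizer $t$. Put
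\[
\tU=\{b\in L_2\;|\;b\equiv1\}.
\]

\begin{lem}\label{lem:tube}
The image $U$ of $\tU\to X_2$, $b\mapsto be_0$, is open. The pullback $D(U)\to D(\tU)$ is fully faithful, and remains so after any base change.
\end{lem}
\begin{proof}
The subfunctor $\sfG_n(R^+)$ of $\sfG_n(R)$ is open, so $L_2/L_n^+$ is open in $X_2$ by \eqref{eq:pres}. We show that $\tU L_n^+$ is open in $L_2$. The ring $W(R^+)$ is $[t]$-adically complete, and $W(R^+)/[t]$ is $\calO$-flat. As $\calG_n$ is smooth, $b$ lies in $\tU L^+_n$ if and only if its image lies in $\calG_n(W(R^+)/[t])$ for some $t$. Evaluate finitely many generators of the algebra $\calO(\calG_n)$ at $b$, and write the results as $y_i/(\varpi\xi)^m$ with $y_i\in W(R^+)$. The condition is that all $y_i$ lie in $(\varpi^{3m},[t])$ for some $t$. This says that their first $3m$ Teichm\"uller coefficients are topologically nilpotent, which is an open condition.

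The map $\tU\to U$ is a torsor under $\tU\cap L_n^+$. Formal coordinates at the unit of $\calG_n$ identify this sheaf with a finite power of $S\mapsto\bigcup_t[t]W(R^+)$. It is contracted to zero by the homotopy $(a,y)\mapsto[a]y$, where $a\in R^+$ runs through the closed unit disc. Pullback along a relative closed disc is fully faithful. Hence multiplying by $\tU\cap L_n^+$ does not change the cohomology of any \'etale complex on any v-sheaf, and the lemma follows by v-descent.
\end{proof}

\subsection{Fixed points of Frobenius}
Let $\Phi\in W_F$ lift the geometric Frobenius of $k$. Then $\Fr(x)=\sig\circ x\circ\Phi$ is an automorphism of $B$ over $\bar k$ which fixes $s$. It takes the divisor $V(\xi)$ to $V(\sig\xi)$. So pullback of torsors along $\sig$ defines an automorphism $\Fr$ of $X_1$ covering it. This is the Galois action of $\Phi$ composed with the absolute Frobenius, and on $X_{1,s}$ it is $\sig$.

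Let $\Ga=\{(x,\Fr\,x)\}\subset B^2$. Let $\Fix$ be the sheaf of pairs $(b,y)$, with $b\in\tU_\Ga$ and $y\in X_1$ at the first leg, such that $b\cdot\Fr(y)=y$ in $X_2$.

\begin{lem}\label{lem:fix}
The bounded parts of $\Fix$ are proper over $\tU_\Ga$. There is a decomposition into open and closed subsheaves
\[
\Fix=\coprod_{\delta\in G(F)/K(n)}\Fix_\delta,
\]
where $\Fix_\delta$ consists of the points which are v-locally of the form $(g\sig(g)^{-1},ge_0)$ with $g\in L_1$ and $g\equiv\delta$.
\end{lem}
\begin{proof}
By Lang's theorem, $\Fix$ is a $\sfG_n(k)$-torsor over the analogous closed subsheaf of $\tU_\Ga\times_B\Gr_1$. This gives properness. Locally write $y=ge_0h$ with $g\in L_1$ and $h\in\sfG_n$. Then $g^{-1}b\sig(g)\in L^+$. By Lang's theorem for $L^+$, we may change $g$ so that $b\sig(g)=g$. Then $\sig(h)=h$, and changing $g$ by an element of $K$ gives $h=1$. Now $g$ is unique up to a continuous map $|S|\to K(n)$, and $g\equiv\sig(g)$.

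If $a\in W(R^+)$ is $\sig$-invariant modulo $[t]$, then $\sig^i(a)$ converges to an element of $W(R^+)^\sig=C^0(|S|,\calO)$ congruent to $a$. So $g$ is congruent to a unique continuous map $|S|\to G(F)$. Its class modulo $K(n)$ is locally constant and independent of choices.
\end{proof}

\section{Nearby cycles with coefficients}\label{sec:good}

In this section $\calS=\calS_{V_1\boxtimes\cdots\boxtimes V_d}$ is a Satake sheaf on $\Gr_{d,\eta}$, where the $V_i$ are representations of the dual group $G^\vee$ on finite free $\La$-modules. It is ULA over $\eta^d$.

\begin{dfn}
A constructible $\algQl$-complex $\calF$ on $\sfG_{n,\bar k}$ is \emph{good} if the following holds for $d=1,2$ and all $\calS$. The complex $j_*(\calS\boxtimes\calF)$ lies in the thick subcategory of $D(X_d)_\bbQ$ generated by the complexes which are ULA over $B^d$ and have constructible special fiber.
\end{dfn}

Good complexes form a thick subcategory, which depends only on $\calG_{\breve\calO}$ and $n$.

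\subsection{Rank one coefficients}
Let $T$ be the centralizer of a maximal split torus of $G_{\breve F}$ whose apartment contains the facet of $\calG$. Let $N$ be its normalizer, and $\calT$ its connected N\'eron model. Let $\calJ$ be a smooth affine $\breve\calO$-model of $G$ with connected special fiber, such that $\breve J=\calJ(\breve\calO)$ satisfies
\[
\calT(\breve\calO)\cdot\calG_n(\breve\calO)\subset\breve J\subset\calG(\breve\calO).
\]
Let $\sfJ\subset\sfG_{n,\bar k}$ be the image of the pro-algebraic group $\breve J$. Let $\theta$ be a multiplicative rank one $\La$-local system of finite order on $\sfJ$. We impose the following condition on intertwining.
\begin{itemize}
\item[(I)] For $g\in G(\breve F)\setminus\breve JN(\breve F)\breve J$, the local system $\theta(h)\otimes\theta(g^{-1}hg)^{-1}$ is non-trivial modulo $\mathfrak m$ on the neutral component of $\breve J\cap g\breve Jg^{-1}$.
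\end{itemize}

\begin{thm}\label{thm:rankone}
Under \textup{(I)}, the complex $j_*(\calS\boxtimes\theta)$ is ULA over $B^d$ with constructible special fiber. In particular, $\theta$ is good.
\end{thm}
\begin{proof}
Put $X=X_d$, $\calA=\calS\boxtimes\theta$, $\calZ=j_*\calA$ and $\calZ'=j_*\bbD\calA$. Up to a shift, $\bbD\calA$ has the same form as $\calA$, with $\theta^{-1}$ in place of $\theta$. Let $\calC$ be the reduction modulo $\mathfrak m$ of the cone of $\calZ'\boxtimes\calZ\to j_*(\bbD\calA\boxtimes\calA)$. By Lemma \ref{lem:j} ii), $\calZ$ is ULA if $\calC=0$.\smallskip

\noindent{\it Step 1: The support of $\calC$.}
First, $\calC$ is supported over $s^d$. This is clear for $d=1$. For $d=2$ we may assume the theorem for $d=1$. Where $V(\xi_1)$ is disjoint from $V(\varpi\xi_2)$ we have $X_2=\Gr_{1,\eta}\times X_1$, and $\calA$ has the ULA extension $\calS_{V_1}\boxtimes j_*(\calS_{V_2}\boxtimes\theta)$. By Lemma \ref{lem:j}, $\calC$ vanishes on this locus, which contains $\eta\times s$. The same applies to $s\times\eta$.

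The connected group $\sfQ=H_{\calJ,s}\times\sfJ$ acts on $X_s$ by $(h,h')y=hyh'^{-1}$. It carries the local system $\theta_\sfQ=\theta\boxtimes\theta^{-1}$. The corresponding equivariance of $\calA$ and smooth base change give
\begin{equation}\label{eq:equiv}
\calZ_s(hyh'^{-1})\simeq\theta_\sfQ(h,h')\otimes\calZ_s(y).
\end{equation}
If $f$ is the projection from the universal stabilizer to $X_s$, we deduce $\calZ_s\otimes f_!\La\simeq\calZ_s\otimes f_!\theta_\sfQ$. A multiplicative local system which is non-trivial modulo $\mathfrak m$ on the neutral component has no compactly supported cohomology. So by (I) the constructible complex $f_!\theta_\sfQ$ vanishes outside the orbits $O_w=\sfQ\cdot we_0$, $w\in N(\breve F)$. Hence so does $\calZ_s$. A bounded part of $X_s$ contains only finitely many $O_w$. In the same way, $\calC$ satisfies the analogue of \eqref{eq:equiv} for $\sfQ^2$, and vanishes outside the orbits $O_{w'}\times O_w$.\smallskip

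\noindent{\it Step 2: Actions of $\bbG_m$.}
Choose a cocharacter $\la\co\bbG_m\to\calT$ with centralizer $T$ in $G_{\breve F}$, divisible by the order of $\theta$. For $w\in N(\breve F)$ let $\bbG_m$ act on $X$ by
\begin{equation}\label{eq:action}
a\cdot y=\la([a])\,y\,\la_w([a])^{-1},\qquad\la_w=w^{-1}\la w .
\end{equation}
This fixes $we_0$, and $\calA$ and $\calZ$ are equivariant.

Lemma \ref{lem:HL} applies to this action. Indeed, a closed embedding $\calG\subset\GL_m$ turns $\calP$ into a vector bundle $\calV$. The graph of $\epsilon$ defines a bundle $\calV'$ between $\varpi^n(\calV\oplus\calO^m)$ and $\calV\oplus\calO^m$, and being such a graph is a locally closed condition. So $(\calV,\calV')$ gives an equivariant locally closed embedding of $X$ into the product of the Grassmannians of $\GL_m$ and $\GL_{2m}$ for the divisor $V(\varpi\xi)$.

We claim that $\HL(\calZ)=j_*\HL(\calA)$ is ULA. By \eqref{eq:generic} we have $\HL(\calA)=\HL(\calS)\boxtimes\HL(\theta)$. The complex $\HL(\theta)$ on $\sfG_n$ is constructible. It satisfies $\HL(\theta)(ch)\simeq\theta(c)\otimes\HL(\theta)(h)$ for $c$ in the jet group of $\calT$, because left translation by $c$ commutes with \eqref{eq:action}.

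The constant term functor corresponds to restriction to the dual torus \cite[VI.9--VI.11]{FS}. So $\HL(\calS)$ is a finite sum of constant perfect complexes $P_\nu$, placed on the sections of $\Gr_{d,\eta}$ given by $\nu=(\nu_i)\in X_*(T)^d$. By Ansch\"utz's theorem for $\calT$, each $\nu_i$ is represented by some $g_i\in\calT(W(\calO_{C^\flat})[1/\xi])$. Put $g=\prod_ig_i(x_i)$, and consider the closed immersion
\[
B^d\times\sfG_n\to X,\qquad h\mapsto ge_0h.
\]
The $\nu$-th summand of $\HL(\calA)$ is the direct image of $P_\nu\otimes\theta(\bar g)\otimes\HL(\theta)(h)$ along its generic fiber. Here $\theta(\bar g)=\boxtimes_i\theta(\bar g_i)$ is constant, as $\eta$ is a geometric point. So the summand has a ULA extension, and Lemma \ref{lem:j} i) proves the claim. It holds equally for $\calZ'$.\smallskip

\noindent{\it Step 3: Vanishing of $\calC$.}
Suppose $\calC\neq0$. Choose $O=O_{w'}\times O_w$ of maximal dimension with $\calC|_O\neq0$. Then $O$ is open in the support, and the stalk of $\calC$ at $y_0=(w'e_0,we_0)$ is non-zero. Let $\bbG_m$ act on the two factors by \eqref{eq:action} for $w'$ and $w$. By Step 2, $\HL(\calZ'\boxtimes\calZ)$ is ULA. Lemmas \ref{lem:j} i) and \ref{lem:HL} give $\HL(\calC)=0$.

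On the other hand, $\HL(\calC)_{y_0}=R\Ga_c(O^+,\calC)$, where $O^+$ is the attractor of $y_0$ in $O$. The action on $O$ is through a cocharacter of the stabilizer of $y_0$ in $\sfQ^2$. Let $\sfV\subset\sfQ^2$ be the connected unipotent subgroup contracted by this cocharacter, cf.~\cite[\S2.1]{CGP}. Comparing tangent spaces on smooth models of these perfect groups shows that $\sfV y_0$ is open in $O^+$. Being $\bbG_m$-stable, it equals $O^+$. The stabilizer of $y_0$ in $\sfV$ is contracted too, hence connected. Thus $O^+$ is a perfect affine space, and $\sfV\to O^+$ has a section.

A multiplicative local system on $\sfQ^2$ is invariant under conjugation, and is therefore trivial on $\sfV$. By equivariance $\calC|_{O^+}$ is constant, so $R\Ga_c(O^+,\calC)$ is a shift of $\calC_{y_0}\neq0$. This contradiction shows that $\calZ$ is ULA.\smallskip

\noindent{\it Step 4: Constructibility.}
Let $O_w$ be open in the support of $\calZ_s$. By \eqref{eq:equiv}, the pullback of $\calZ_s$ along the smooth orbit map $\sfQ\to O_w$ is $\theta_\sfQ\otimes P$ for a complex of $\La$-modules $P$. This pullback is ULA, so $P$ is perfect and $\calZ_s|_{O_w}$ is constructible. Its extension by zero is constructible, hence ULA. So the restriction of $\calZ_s$ to the remaining orbits is ULA, and we conclude by induction.
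\end{proof}

\subsection{Coefficients of depth zero}
We write $*$ for convolution of complexes on a group, formed with $!$-direct image.

\begin{thm}\label{thm:lang}
Let $\rho$ be a representation of $\sfG(k)$, and let $\calF'$ be any constructible complex on $\sfG_{\bar k}$. Then the pullback of $\calL_\rho*\calF'$ to $\sfG_{1,\bar k}$ is good.
\end{thm}
\begin{proof}
Fix a Borel subgroup $\sfB=\sfT\sfU$ of $\sfG$ over $k$. Let $\calB=\sfG/\sfB$, and let $\pr\co\calB\times\sfG\to\sfG$ be the projection. Call $\calK\in D^b_c(\calB\times\sfG,\La)$ \emph{monodromic} if
\[
\calK(a\sfB,ayh)\simeq\theta(y)\otimes\calK(a\sfB,ah),\qquad(a,y,h)\in\sfG\times\sfB\times\sfG,
\]
for some multiplicative local system $\theta$ of finite order on $\sfT$, inflated to $\sfB$. This property is preserved by convolution on the right in the variable $h$. So it suffices to prove the following two statements.\smallskip

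\noindent{\it Step 1: If $\calK$ is monodromic, then the pullback of $\pr_!\calK$ is good.}
Theorem \ref{thm:rankone} applies to $\theta$ and the Iwahori model $\calJ$ defined by $\sfB$, since (I) is empty by the Bruhat decomposition. Put $\calZ=j_*(\calS\boxtimes\theta)$. Let $\calK'$ be the direct image of $\calK$ along the closed immersion
\[
\calB\times\sfG\to\calB^2\times\sfG,\qquad(a\sfB,h)\mapsto(a\sfB,h^{-1}a\sfB,h),
\]
pulled back to $\calB^2\times\sfG_1$. As $\calB^2$ is proper, it is enough to show that $j_*(\calS\boxtimes\calK')$ on $\calB^2\times X_d$ is ULA over $B^d$ with constructible special fiber. This is Zariski local on $\calB^2$.

Over a translate of the big cell, $\sfG\to\calB$ has a section which lifts to a map of v-sheaves with values in $S\mapsto\calG(\calO(\calY_S))$. Indeed, the product of the negative root groups of $\calG_{\breve\calO}$ is an affine space as a scheme. Its special fiber maps onto the big cell, this map has a section, and we take Teichm\"uller lifts of the coordinates.

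Let $Q\subset\calB^2$ be an open on which we have such lifts $a,a'$ of the two projections. The automorphism $y\mapsto aya'^{-1}$ of $Q\times X_d$ is algebraic on the special fiber. As $\calS$ is equivariant, it pulls $\calS\boxtimes\calK'$ back to $\calK(a\sfB,aa'^{-1})\boxtimes\calS\boxtimes\theta$. This has the ULA extension $\calK(a\sfB,aa'^{-1})\boxtimes\calZ$, whose special fiber is constructible. Now apply Lemma \ref{lem:j} i).\smallskip

\noindent{\it Step 2: After inverting $\ell$, the thick subcategory generated by these $\pr_!\calK$ contains $\calL_\rho$.}
Let $\on{Spr}$ be the direct image of $\algQl$ along the Springer map $\sfG\times^\sfB\sfU\to\sfG$. The Gysin and restriction maps for the fiber $\calB$ over $1$ give maps from a shifted skyscraper at $1$ to $\on{Spr}$ and back. Their composite is the self-intersection number of $\calB$, which is the order of the Weyl group up to sign. So a shift of $\calL_\rho$ is a direct summand of
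\[
\on{Spr}*\calL_\rho=\pr_!\phi^*\phi_!\pr^*\calL_\rho,
\]
where $\phi\co\calB\times\sfG\to Y=(\sfG/\sfU\times\sfG/\sfU)/\sfT$ is given by $(a\sfB,h)\mapsto(a,h^{-1}a)$.

The sheaf $\calL_\rho$ is equivariant for $\sig$-conjugation. Hence $\phi_!\pr^*\calL_\rho$ is equivariant for the action $g(a,a')=(ga,\sig(g)a')$. The orbits are the sets $Y_w=\{a'^{-1}\sig(a)\in\sfB w\sfB\}$, for $w$ in the Weyl group of $\sfG$. By d\'evissage, we are left with the extension by zero of an irreducible equivariant local system on some $Y_w$.

The subvariety $\{a'^{-1}\sig(a)\in\sfU\dot w\sfU\}$ of $(\sfG/\sfU)^2$ is a single orbit with connected stabilizers. It is a torsor over $Y_w$ under the kernel of the Lang isogeny $c\mapsto w^{-1}(c)^{-1}\sig(c)$ of $\sfT$. So our local system is attached to a character of this kernel, and is defined over $\La$. Under $(a,a')\mapsto(ac,a')$, the torsor is twisted by the fiber of the isogeny over $\sig(c)^{-1}$. Thus the local system is tensored by $\theta(c)$, for a multiplicative local system $\theta$ of finite order. As $\phi(a\sfB,ayh)=(ay,h^{-1})$, the pullback of its extension by zero along $\phi$ is monodromic.
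\end{proof}

\section{Test functions for local models of depth zero}\label{sec:test}

\subsection{Statement of theorem}
Let $n\geq1$ be arbitrary, and let $\Phi\in W_F$ lift the geometric Frobenius of $k$. Let $V$ be a representation of ${}^LG$ on a finite free $\La$-module, all of whose highest weights $\mu$ have $d_\mu$ of the same parity $d_V$. Let $e$ be an endomorphism of $V$ commuting with $G^\vee$ and $\Phi$. Let $z$ be the excursion operator which acts on a smooth irreducible representation $\pi$ of $G(F)$ by $\tr(\varphi_\pi(\Phi)e\,|\,V)$.

Let $\calF$ be a constructible $\algQl$-complex on $\sfG_{n,\bar k}$ with a map $\sig^*\calF\to\calF$. We regard its trace function $f$ as a function on $G(F)$ supported on $K$. Let $\calF^\vee$ be the pullback of $\bbD\calF$ under inversion. The descent datum $\Fr^*\calS_V\simeq\calS_V$, composed with $e$, gives a map $\Fr^*\calS_V\to\calS_V$. Together these maps induce
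\[
u\co\Fr^*\calA\to\calA,\qquad\calA=j_*(\calS_V\boxtimes\calF).
\]
On the stalks at rational points of the special fiber, $u$ is the action of $\Phi e$.

\begin{thm}\label{thm:trace}
If $\calF$ and $\calF*\calF^\vee$ are good, then for all $\delta\in G(F)$
\[
(-1)^{d_V}\tr\big(u\,|\,\Psi(\calS_V\boxtimes\calF)_\delta\big)=(z*f)(\delta).
\]
\end{thm}

Some hypothesis on $\calF$ is needed. For $G=\bbG_m$, the standard character $V$ and a skyscraper $\calF$, the nearby cycles vanish while $z*f\neq0$.

\subsection{Reducing the Main Theorem to Theorem \ref{thm:trace}}\label{sec:reduction}
The spaces $X_d$ do not change if $F$ is replaced by $F_r$, and $\Phi$ is a geometric Frobenius lift for $F_r$. We apply Theorem \ref{thm:trace} over $F_r$ with $n=1$. Let $V$ be induced from $V_{\{\mu\}}$ along $W_{EF_r}\subset W_{F_r}$, and let $e$ be the projector onto $V_{\{\mu\}}$. Let $\calF$ be the pullback of $\calL_\rho$ to $\sfG_1$, so that $f=\Theta_{\rho,r}$.

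The kernel of $\sfG_1\to\sfG$ is connected unipotent. So $\calF*\calF^\vee$ is the pullback of $\calL_\rho*\calL_\rho^\vee$ up to shift and twist, and both complexes are good by Theorem \ref{thm:lang}. By smooth base change, $\Psi(\IC_{\{\mu\}}\boxtimes\calF)$ is the pullback of $\Psi(\IC_{\{\mu\}}\boxtimes\calL_\rho)$. This gives constructibility and the asserted identity. For the regular representation we have $\Theta_{\rho,1}=[K:K^+]\,1_{K^+}$, the unit of $\calH(G(F),K^+)$. This gives the last assertion.\qed

\subsection{Creation and annihilation}\label{sec:cran}
Let $Z$ be the sheaf of triples $(b,y_1,y_2)$, where $b\in\tU$, the point $y_i\in X_1$ is at the $i$-th leg, and $y_1=by_2$. It is closed in $\tU\times_BX_1$. With $\pr\co Z\to\tU$ the projection, put
\[
\calM(\calA)=\pr_!\big(\calA(y_1)\otimes\bbD\calA(y_2)\big).
\]
Over $\Ga$ we have the map $(\Fr\,y_1,y_2)\co Z_\Ga\to X_1\times_BX_1$. The preimage of the diagonal is $\Fix$. Let $\mathbf 1\co B\to\tU$ be the section $b=1$ over the diagonal of $B^2$, along which $y_1=y_2$. The maps $(u\otimes1)\circ\on{coev}$ and $\on{ev}$ give
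\begin{equation}\label{eq:cran}
\cre_\calA\co\pr_!\La_{\Fix}\to\calM(\calA)|_\Ga,\qquad\ann_\calA\co\mathbf 1^*\calM(\calA)\to\La .
\end{equation}

The same construction applies to the two factors of \eqref{eq:generic}. For $(\Gr_{1,\eta},\calS_V)$ it gives spaces $Z'$ and $\Fix'$, a complex $\calM(\calS_V)$ on $\tU_\eta$, and maps $\cre_V$ and $\ann_V$. By \cite[VI.8.2]{FS}, the sheaf $\calS_{V^*}$ is the pullback of $\bbD\calS_V$ under reversal of modifications, and the unit and counit of this duality are induced by \eqref{eq:coev}. In particular, $\calM(\calS_V)$ is the pullback of $\calS_{V\boxtimes V^*}$ from $\Gr_{2,\eta}$.

For $(\sfG_n,\calF)$, with $\sfG_n$ in place of $\tU$, it gives the complex $\calE=\calF*\calF^\vee$ and maps
\[
\cre_\calF\co\calR\to\calE,\qquad\ann_\calF\co\calE_1\to\La.
\]
Here $\calR$ is the direct image of $\La$ under the Lang map of $\sfG_n$, so that $\calR_1=\La[\sfG_n(k)]$. By \eqref{eq:LT},
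\begin{equation}\label{eq:f}
\ann_\calF\,\cre_\calF[h]=f(h),\qquad h\in\sfG_n(k).
\end{equation}
The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
\calM(\calA)_\eta=\calM(\calS_V)\otimes\calE(\bar b),\qquad(\pr_!\La_{\Fix})_\eta=\pr_!\La_{\Fix'}\otimes\calR(\bar b).
\end{equation}
Under these identifications, the generic fibers of \eqref{eq:cran} are $\cre_V\otimes\cre_\calF$ and $\ann_V\otimes\ann_\calF$.

Fix $\delta\in G(F)$. By Lemma \ref{lem:fix}, the characteristic function of $\Fix_\delta$ is a section $1_\delta$ of $\pr_!\La_{\Fix}$.

\begin{prop}\label{prop:exc}
There is a class $c\in H^0(\tU_\eta,\calM(\calS_V)\otimes\calR(\bar b))$ with the following properties.\smallskip\\
i\textup{)} Its restriction over $\Ga_\eta$ is $(\cre_V\otimes1)(1_\delta)$.\smallskip\\
ii\textup{)} One has $(\ann_V\otimes1)(\mathbf 1^*c)=(-1)^{d_V}\sum_{h\in\sfG_n(k)}(z*1_{K(n)})(h^{-1}\delta)\,[h]$.
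\end{prop}
\begin{proof}
We apply the results of \cite{FS} modulo powers of $\mathfrak m$ and pass to the limit.\smallskip

\noindent{\it Step 1: The excursion operator.}
Let $\Pi=\La[G(F)/K(n)]$, viewed as a sheaf on $\on{Bun}_G$ by extension by zero from the trivial stratum. Let $\Mod\to\eta^2$ classify modifications $\calP_-\dashrightarrow\calP_+$ at the two legs on the Fargues--Fontaine curve, where $\calP_+$ is the trivial bundle. We evaluate Satake sheaves on the position of $\calP_+$ relative to $\calP_-$. Let $\calH$ be the direct image of $\calS_{V\boxtimes V^*}\otimes\Pi(\calP_-)$ on $\eta^2$. By \cite[IX.2]{FS} it is a constant complex, with an action of $W_F^2$ which describes its descent to $(\on{Div}^1)^2$.

Both $\Ga_\eta$ and the diagonal $\Delta_\eta$ map to the diagonal of $(\on{Div}^1)^2$. So the copairing of $V$ and $V^*$ followed by $e\otimes1$, and the pairing, define the outer maps in
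\begin{equation}\label{eq:exc}
\Pi\longrightarrow H^0(\Ga_\eta,\calH)\overset{\simeq}{\longleftarrow}H^0(\eta^2,\calH)\overset{\simeq}{\longrightarrow}H^0(\Delta_\eta,\calH)\longrightarrow\Pi .
\end{equation}
The two lifts of the diagonal differ by the action of $(\Phi,1)$. Thus \eqref{eq:exc} is the composite which defines the excursion operator of $\tr(\varphi(\Phi)e\,|\,V)$, cf.~\cite[VIII.4, IX.4]{FS}, except that the modifications are oriented opposite to \S\ref{sec:conv}. Reversing them induces the Chevalley involution up to an inner automorphism \cite[VI.12.1]{FS}. This corresponds to passing to contragredients \cite[IX.5.3]{FS}. So \eqref{eq:exc} is the action of the distribution $g\mapsto z(g^{-1})$, and the coefficient of $[h]$ in the image of $[\delta]$ is $(z*1_{K(n)})(h^{-1}\delta)$.

Let $c_0\in H^0(\eta^2,\calH)$ be $(-1)^{d_V}$ times the image of $[\delta]$.\smallskip

\noindent{\it Step 2: Ordering the legs.}
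For $i\in\bbZ$ let $D_i\subset\eta^2$ be the locus where $V(\xi_2)=V(\sig^i\xi_1)$. These closed subsheaves form a locally finite family. Their union is the locus where the legs meet on the curve. We define a proper map $\widetilde\Mod\to\Mod$ as in \cite[\S23.4]{SW20}. It classifies factorizations $\calP_-\dashrightarrow\calP'\dashrightarrow\calP_+$, whose first step is at the first leg away from $\bigcup_{i\geq1}D_i$, and at the second leg away from $\bigcup_{i\leq0}D_i$. On the overlap both spaces are equal to $\Mod$.

The twisted exterior products of $\calS_V$ and $\calS_{V^*}$ glue to a sheaf $\tilde\calS$. Its direct image is the fusion product $\calS_{V\boxtimes V^*}$. Over $\Delta_\eta\subset D_0$ this is the convolution $\calS_V\star\calS_{V^*}$, and over $\Ga_\eta\subset D_1$ it is $\calS_{V^*}\star\calS_V$. The resulting isomorphism of the two convolutions is $(-1)^{d_V}$ times the commutativity constraint, by the sign convention in \cite[VI.9]{FS}. We may therefore regard $c_0$ as a class in $H^0(\widetilde\Mod,\tilde\calS\otimes\Pi(\calP_-))$. Over $\Ga_\eta$ it is $(e\otimes1)\on{coev}\otimes[\delta]$, supported on the locus $\calP_-=\calP_+$. The last map in \eqref{eq:exc} restricts a class over $\Delta_\eta$ to this locus and applies $\on{ev}$.\smallskip

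\noindent{\it Step 3: A period map.}
Let $(b,y_1,y_2)\in Z'(S)$. On $Y_S=\calY_S\setminus V(\varpi)$ we define meromorphically trivialized torsors $\calP_i$, $i\in\bbZ$. Take $\calP_0$ trivial, $\calP_1=y_1$, and $\calP_{i+2}=b\cdot\sig^*\calP_i$. Then $\calP_{2i+1}$ is a modification of $\calP_{2i}$ along $\sig^i\xi_1$, in position $\sig^iy_1$. It is also a modification of $\calP_{2i+2}$ along $\sig^i\xi_2$, in position $\sig^iy_2$. These divisors are locally finite on $Y_S$. So the $\calP_i$ converge for $i\to\pm\infty$ to $b\sig$-stable torsors, which descend to bundles $\calP_\pm$ on the curve.

As $b\equiv1$, in a faithful representation we have $b=1+[t]y/\xi^m$ with $y$ integral. Hence
\[
\beta=b\,\sig(b)\,\sig^2(b)\cdots
\]
converges meromorphically on $Y_S$. It satisfies $b\sig(\beta)=\beta$ and trivializes $\calP_+$. Near any point at most two steps of the chain are non-trivial. Where $\sig^i\xi_1$ meets $\sig^{i'}\xi_2$, which happens over $D_{i-i'}$, the step at the first leg comes first if and only if $i\leq i'$. So the chain defines a map $\psi\co Z'\to\widetilde\Mod$. Reading the two modifications at $\xi_1$ and $\xi_2$ gives
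\[
\psi^*\tilde\calS=\calS_V(y_1)\otimes\bbD\calS_V(y_2).
\]

The $\calG$-valued solutions $\gamma$ of $b\sig(\gamma)=\gamma$ in a neighborhood of $V(\varpi)\subset\calY_S$ form a pro-\'etale $K$-torsor, cf.~\cite[Prop.~22.6.1]{SW20}. It induces the $G(F)$-torsor $\mathbb L$ of trivializations of $\calP_-$. Its quotient by $K(n)$ is the fiber of the Lang map over $\bar b$. Projection onto these basis vectors gives a map
\begin{equation}\label{eq:proj}
\Pi(\calP_-)=\La[\mathbb L/K(n)]\longrightarrow\calR(\bar b).
\end{equation}
We let $c$ be the image of $\psi^*c_0$ under \eqref{eq:proj}. Since bounded parts of $Z'$ are proper over $\tU_\eta$, this is a class of the required kind.\smallskip

\noindent{\it Step 4: The two restrictions.}
Over $\Ga_\eta$, the chain near $\xi_2$ is $\calP_1\dashrightarrow\calP_2\dashrightarrow\calP_3$. Its ends are in positions $y_2$ and $\Fr\,y_1$ relative to $\calP_2$. So $\psi$ pulls the locus $\calP_-=\calP_+$ back to $\Fix'$. Reading the modification at the first leg at $\xi_1$ instead of $\sig\xi_1$ is the descent datum of $\calS_V$. Hence $\psi$ pulls $(e\otimes1)\on{coev}$ back to $\cre_V$.

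By Lemma \ref{lem:fix}, a point of $\Fix'$ is locally given by $g\in L_1$ with $b=g\sig(g)^{-1}$ and $g\equiv\delta'$ for some $\delta'\in G(F)$. Then $\beta=\lim_ig\sig^i(g)^{-1}=g\delta'^{-1}$, and the solutions $\gamma$ form the coset $gK$. The vector $[\delta]$ corresponds to $[\beta\delta]\in\La[\mathbb L/K(n)]$. So \eqref{eq:proj} sends it to zero unless $\delta'\in\delta K$. In that case we may take $\delta'=\delta$, and the image is $[\bar g]$. This is the section $1_\delta$, which proves i).

For $b=1$ we have $\beta=1$, and the solutions $\gamma$ form the group $K$. So \eqref{eq:proj} is the projection $\Pi\to\La[K/K(n)]$. Moreover, $\psi$ identifies the fiber of $Z'$ over $\mathbf 1$ with the locus $\calP_-=\calP_+$ over $\Delta_\eta$. Now ii) follows from Steps 1 and 2.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trace}}
We work in the isogeny categories. Let $\calN$ be the pullback to $\tU$ of the complex $j_*(\calS_{V\boxtimes V^*}\boxtimes\calE)$ on $X_2$. By \eqref{eq:kunneth} we have $\calN_\eta=\calM(\calA)_\eta$. The complex $\bbD\calA$ is equivariant under $L_n^+$, which acts through $H_{\calG_n}$. Hence $\calM(\calA)$ is also pulled back from $U$. By Lemma \ref{lem:tube} and adjunction, the identification of generic fibers extends to a map
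\[
\kappa\co\calM(\calA)\to\calN,
\]
and the class $(1\otimes\cre_\calF)(c)$ extends to a class $\tilde c\in H^0(\tU,\calN)$. Since $j_*\La=\La$ on $B$, the generic fiber of $\ann_\calA$ extends to a map $\ann_\calN\co\mathbf 1^*\calN\to\La$, and $\ann_\calN\circ\kappa=\ann_\calA$. The element
\[
a=\ann_\calN(\mathbf 1^*\tilde c)\in H^0(B,\La)_\bbQ=\La[1/\ell]
\]
is a constant. We compute it at $\eta$ and at $s$.

At $\eta$, Proposition \ref{prop:exc} ii) and \eqref{eq:f} give
\[
a=(-1)^{d_V}\sum_{h\in\sfG_n(k)}f(h)\,(z*1_{K(n)})(h^{-1}\delta)=(-1)^{d_V}(z*f)(\delta).
\]

The point $\mathbf 1(s)$ also lies over $\Ga$. Since $\calE$ is good, Lemma \ref{lem:j} i) applies to the restriction of $j_*(\calS_{V\boxtimes V^*}\boxtimes\calE)$ over $\Ga\simeq B$. Together with Lemma \ref{lem:tube}, it shows that a class in $H^0(\tU_\Ga,\calN)$ is determined by its generic fiber. So Proposition \ref{prop:exc} i) implies
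\[
\tilde c\,|_{\Ga}=\kappa\big(\cre_\calA(1_\delta)\big).
\]
Therefore $a=\ann_\calA\,\cre_\calA(1_\delta)$, evaluated at $\mathbf 1(s)$. Over this point $Z$ is $X_{1,s}$, the subsheaf $\Fix$ is its set of $k$-points, and $\Fix_\delta$ is the point $\delta$. The complex $\calA_s=\Psi(\calS_V\boxtimes\calF)$ is constructible, and the maps \eqref{eq:coev} commute with base change to $s$. By \eqref{eq:LT} we get $a=\tr(u\,|\,\calA_\delta)$, as required.\qed

\subsection{Values of test functions}\label{sec:values}
We record some consequences of the Main Theorem.\smallskip

\noindent i) For the regular representation, $\Theta_{\rho,r}(g)$ is the number of $h\in\sfG(k_r)$ with $h\sig(h)^{-1}=g$. The Bernstein center commutes with left and right translations, so
\[
\tau^\Phi_{\{\mu\},\rho}(\delta)=\sum_{h\in K_r/K_r^+}\big(z^\Phi_{\{\mu\}}*1_{K_r^+}\big)\big(h^{-1}\delta\sig(h)\big).
\]
Thus for every $r$ this function has the twisted orbital integrals of $[K_r:K_r^+]\,z^\Phi_{\{\mu\}}*1_{K_r^+}$, in accordance with \cite[Conj.~6.1.1]{Hai14}.\smallskip

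\noindent ii) Apply the theorem with $F_r$ as base field. It shows that $z^\Phi_{\{\mu\}}*1_{K^+_r}$ is supported over $M_{\{\mu\}}(k_r)$, which is the $\{\mu\}$-admissible locus by \cite{AGLR}.\smallskip

\noindent iii) On a Bernstein component, the restriction of $\varphi_\pi$ to inertia is constant up to conjugacy, and its cocycle is trivial on an open subgroup. So both sides of the theorem are locally constant in $\Phi$. Form the semisimple functions by averaging over the inertia coset $\Phi I_E$, as in \cite[Appendix]{HR20}. Then $\tau^{\rm ss}_{\{\mu\},\rho}=z^{\rm ss}_{\{\mu\}}*\Theta_{\rho,r}$.\smallskip

\noindent iv) The parameters $\varphi_\pi$ are independent of $\ell$ by \cite{Sc25}. Hence so are these functions, under identifications $\algQl\simeq\mathbb C$ which match $\rho$ and $q^{1/2}$. We do not prove an analogue of the integrality statement of \cite{HR20} for non-trivial $\rho$.

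\section{Test functions in positive depth}\label{sec:positive}

In this section $\calG$ is split reductive, with split maximal torus $T$.

\subsection{Proof of Theorem A}\label{sec:roche}
For a root $\alpha$, let $c_\alpha\geq1$ be minimal such that $\chi\circ\alpha^\vee$ is trivial on $1+\varpi^{c_\alpha}\calO$. Put $f(\alpha)=\lfloor c_\alpha/2\rfloor$ for $\alpha>0$ and $f(\alpha)=\lceil c_\alpha/2\rceil$ for $\alpha<0$. We use the following results of \cite[\S3, Thm.~4.15]{Ro98}. The function $f$ is concave. The group $J_\chi$ generated by $T(\calO)$ and the $U_\alpha(\varpi^{f(\alpha)}\calO)$ has an Iwahori decomposition. The projection to $T(\calO)$ is a homomorphism modulo $T_f=\prod_\alpha\alpha^\vee(1+\varpi^{c_\alpha}\calO)$, and $\rho_\chi$ is its composite with $\chi$. Finally, every element intertwining $\rho_\chi$ lies in $J_\chi N(F)J_\chi$.

The $c_\alpha$ do not change if $\chi$ is replaced by $\chi\circ N_{F_r/F}$ or by its $p$-primary part $\chi_p$. Let $\calJ$ be the Bruhat--Tits model attached to $f$. Take $n\geq\max_\alpha c_\alpha$ such that $\chi$ factors through $T(\calO/\varpi^n)$. Through the Lang isogeny, $\chi$ gives a multiplicative local system on the jet group of $T$, with trace functions $\chi\circ N_{F_r/F}$.

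By the conditions on $p$, the quotient of $X_*(T)$ by the span of any set of coroots has no $p$-torsion. Choose coroots independent modulo $p$, in order of increasing $c_\alpha$. This shows that the algebraic group underlying $T_f$ is the direct product of some of its displayed factors. The local system is trivial on each of them. It therefore defines a multiplicative local system $\theta_\chi$ on $\sfJ$, with trace functions $\rho_{\chi\circ N_{F_r/F}}$.

We check (I). After moving $g$ within $g\breve J$, we may assume that it is defined over a finite extension of $F$. Suppose the local system in (I) is trivial modulo $\mathfrak m$ on the neutral component. Then it has $\ell$-power order there, so the corresponding local system for $\chi_p$ is geometrically constant on every component. As it has finite order, its trace function over $k_r$ is $1$ for sufficiently divisible $r$. Thus $g$ intertwines $\rho_{\chi_p\circ N_{F_r/F}}$, and Roche's theorem over $F_r$ gives $g\in\breve JN(\breve F)\breve J$.

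By Theorem \ref{thm:rankone}, $\theta_\chi$ is good. So is $\theta_\chi*\theta_\chi^\vee$, which is geometrically a finite sum of shifts of $\theta_\chi$. Theorem A now follows from Theorem \ref{thm:trace} over $F_r$, as in \S\ref{sec:reduction}.\qed

\subsection{Proof of Theorem B}
Take $\mu$ dominant, and put $z=z^\Phi_{\{\mu\}}$. The preimage of $M_{\{\mu\}}(k)$ in $G(F)$ is $\Omega=\bigcup_{\la\leq\mu}K\varpi^\la K$, with $\la$ dominant. Suppose that $z*1_{K(n)}$ is supported on $\Omega$.

Let $\alpha$ be the highest root of a simple factor with $\langle\alpha,\mu\rangle>0$. Let $I\subset K$ be the standard Iwahori subgroup, and $s_0$ the simple affine reflection attached to $\alpha$. Put $P=I\cup Is_0I$. Its pro-unipotent radical satisfies $K(2)\subset P^+\subset I$. So $1_{P^+}$ is a sum of $K$-translates of $1_{K(n)}$, and $\phi=z*1_{P^+}$ is supported on $\Omega$. The function $\phi$ is invariant under conjugation by $P$.

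The parameters $\varphi_\pi$ are compatible with parabolic induction and class field theory \cite[I.9.6]{FS}. Hence $z*1_I$ is the Bernstein function of $V_{\{\mu\}}$, which does not vanish at $\varpi^\mu$, cf.~\cite{Hai01}. As $1_I$ is a sum of $I$-translates of $1_{P^+}$, we have $\phi(g)\neq0$ for some $g\in I\varpi^\mu$.

Let $t_\mu$ be the translation defined by $\varpi^\mu$. It does not commute with $s_0$, so the elements $t_\mu$, $s_0t_\mu$, $t_\mu s_0$, $s_0t_\mu s_0$ are distinct. If $w$ is the shortest of them, then $w^+=s_0ws_0$ has length $\ell(w)+2$, and dominates all four in the Bruhat order. One of $s_0t_\mu$ and $t_\mu s_0$ lies in $K\varpi^{\mu+\alpha^\vee}K$, hence outside $\Omega$. As $\Omega$ is closed under going down in the Bruhat order, $Iw^+I$ does not meet $\Omega$.

Write $g=g_1\dot wg_2$ with $g_1,g_2\in P$. Since $P/I$ has $q+1\geq3$ elements, there is $h\in P$ with $hI\neq g_1I$ and $hI\neq g_2^{-1}I$. Then
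\[
h^{-1}gh\in Is_0I\,\dot w\,Is_0I=Iw^+I,
\]
while $\phi(h^{-1}gh)=\phi(g)\neq0$. This is a contradiction.

Finally, the Lang sheaf of the regular representation of $\sfG_n(k)$ has trace function $[K:K(n)]\,1_{K(n)}$ over $k$. The corresponding nearby cycles vanish outside $\Omega$. This gives the last assertion.\qed

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky: {\it Automorphic functions as the trace of Frobenius}, arXiv:2102.07906.

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c{c}o, T.~Richarz: {\it On the $p$-adic theory of local models}, arXiv:2201.01234, to appear in Ann.\ of Math.

\bibitem[An22]{An22} J.~Ansch\"utz: {\it Extending torsors on the punctured $\on{Spec}(A_{\inf})$}, J.\ reine angew.\ Math.\ 783 (2022).

\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber, G.~Prasad: {\it Pseudo-reductive groups}, Cambridge Univ.\ Press, 2010.

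\bibitem[DT25]{DT25} G.~Dhillon, J.~Taylor: {\it The universal monodromic Arkhipov--Bezrukavnikov equivalence}, arXiv:2501.14156.

\bibitem[FS]{FS} L.~Fargues, P.~Scholze: {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fu26]{Fu26} C.~Fu: {\it Depth-zero local Langlands via shtukas in mixed characteristic}, arXiv:2610.16445.

\bibitem[Ga01]{Ga01} D.~Gaitsgory: {\it Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent.\ Math.\ 144 (2001).

\bibitem[GL17]{GL17} A.~Genestier, V.~Lafforgue: {\it Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Gl21]{Gl21} I.~Gleason: {\it On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.

\bibitem[Hai01]{Hai01} T.~Haines: {\it The combinatorics of Bernstein functions}, Trans.\ Amer.\ Math.\ Soc.\ 353 (2001).

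\bibitem[Hai14]{Hai14} T.~Haines: {\it The stable Bernstein center and test functions for Shimura varieties}, in: Automorphic forms and Galois representations, vol.~2, Cambridge Univ.\ Press, 2014.

\bibitem[HN02]{HN02} T.~Haines, B.~C.~Ng\^o: {\it Nearby cycles for local models of some Shimura varieties}, Compos.\ Math.\ 133 (2002).

\bibitem[HRa12]{HRa12} T.~Haines, M.~Rapoport: {\it Shimura varieties with $\Ga_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 45 (2012).

\bibitem[HR20]{HR20} T.~Haines, T.~Richarz: {\it The test function conjecture for local models of Weil-restricted groups}, Compos.\ Math.\ 156 (2020), arXiv:1805.07081.

\bibitem[HR21]{HR21} T.~Haines, T.~Richarz: {\it The test function conjecture for parahoric local models}, J.\ Amer.\ Math.\ Soc.\ 34 (2021).

\bibitem[La18]{La18} V.~Lafforgue: {\it Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J.\ Amer.\ Math.\ Soc.\ 31 (2018).

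\bibitem[Li22]{Li22} Q.~Li: {\it Compatibility of semisimple local Langlands parameters with parahoric Satake parameters}, arXiv:2205.09152.

\bibitem[LZ22]{LZ22} Q.~Lu, W.~Zheng: {\it Categorical traces and a relative Lefschetz--Verdier formula}, Forum Math.\ Sigma 10 (2022).

\bibitem[Ma25]{Ma25} G.~Marazza: {\it Trace of Frobenius on nearby cycles for a $\Ga_1(p)$-local model}, arXiv:2509.21204.

\bibitem[MV88]{MV88} I.~Mirkovi\'c, K.~Vilonen: {\it Characteristic varieties of character sheaves}, Invent.\ Math.\ 93 (1988).

\bibitem[PR26]{PR26} G.~Pappas, M.~Rapoport: {\it Toric schemes and integral models for Shimura varieties with $\Ga_1(p)$-type level}, arXiv:2602.23245.

\bibitem[PZ13]{PZ13} G.~Pappas, X.~Zhu: {\it Local models of Shimura varieties and a conjecture of Kottwitz}, Invent.\ Math.\ 194 (2013).

\bibitem[Ro98]{Ro98} A.~Roche: {\it Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 31 (1998).

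\bibitem[Sa23]{Sa23} A.~Salmon: {\it Restricted shtukas and $\Psi$-factorizable sheaves}, arXiv:2305.07788.

\bibitem[Sc11]{Sc11} P.~Scholze: {\it The Langlands--Kottwitz approach for the modular curve}, Int.\ Math.\ Res.\ Not.\ (2011).

\bibitem[Sc17]{Sc17} P.~Scholze: {\it \'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Sc25]{Sc25} P.~Scholze: {\it Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[SS13]{SS13} P.~Scholze, S.~W.~Shin: {\it On the cohomology of compact unitary group Shimura varieties at ramified split places}, J.\ Amer.\ Math.\ Soc.\ 26 (2013).

\bibitem[SW20]{SW20} P.~Scholze, J.~Weinstein: {\it Berkeley lectures on $p$-adic geometry}, Ann.\ of Math.\ Stud.\ 207, 2020.

\bibitem[Va07]{Va07} Y.~Varshavsky: {\it Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom.\ Funct.\ Anal.\ 17 (2007).

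\bibitem[Wu21]{Wu21} Z.~Wu: {\it $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas}, arXiv:2110.10350.

\end{thebibliography}

\end{document}
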